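\documentclass[10pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Cy}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\Rm}{\mathcal R}
\newcommand{\vf}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{\bf Essential self-adjointness and the infinite Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
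We prove that the generator of infinitely many Brownian particles with Coulomb repulsion is essentially self-adjoint on smooth cylinder functions, in every dimension $d\ge2$ and at every temperature. This includes the Ginibre process, for which we also show that the corresponding statement in $L^p$ is false when $p>3+\sqrt5$.
\end{abstract}

\section{Introduction}

Infinite systems of interacting Brownian particles,
\begin{equation}\label{sde}
dX^i_t=\sqrt2\,dB^i_t-\beta\sum_{j\ne i}\nabla g(X^i_t-X^j_t)\,dt,\qquad i\in\mathbb N,
\end{equation}
have been studied for almost fifty years, beginning with Lang \cite{La}. Here $g$ is a pair potential on $\R^d$ and $\beta>0$ is the inverse temperature. Let $\mu$ be a Gibbs measure for $g$, and let $b(x,\gamma)$ be the drift of the particle $x$ in the configuration $\gamma$. The Kolmogorov operator
\begin{equation}\label{L}
Lf(\gamma)=\sum_{x\in\gamma}\big(\Delta_xf(\gamma)+b(x,\gamma)\cdot\nabla_xf(\gamma)\big)
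\end{equation}
is symmetric in $L^2(\mu)$ on the class $\Cy$ of smooth cylinder functions. Its Friedrichs extension underlies the construction of the dynamics by Dirichlet forms (see \cite{Sp87,Os96,AKR2}). This is the only self-adjoint extension for free particles \cite{AKR1} and for smooth, rapidly decaying potentials \cite{Sp86,CPY}. To our knowledge the question has remained open for the Coulomb potential
\[
g(x)=-\log|x|\quad(d=2),\qquad g(x)=\frac{|x|^{2-d}}{d-2}\quad(d\ge3),
\]
even for $d=\beta=2$, where $\mu$ is the Ginibre process. We answer it for all $d\ge2$ and $\beta>0$: \emph{$(L,\Cy)$ is essentially self-adjoint} (Theorem \ref{main}). The result holds for every nonempty translation invariant Gibbs measure of finite intensity, without any assumption on the decay of correlations.

Much is known about the Coulomb dynamics itself. Osada \cite{Os12} solved \eqref{sde} in the Ginibre case. Strong existence and pathwise uniqueness, within suitable classes of solutions, are due to Osada and Tanemura \cite{OT20} in that case and to H.~and S.~Osada \cite{OO} for all $d\ge2$ and $\beta>0$. Cores for the Dirichlet form and the equality of its two natural domains are studied in \cite{OT14,KOT}. These results concern probability laws and Markovian extensions of $L$. For essential self-adjointness one has to exclude all \emph{signed, square integrable} solutions of $L^*u=u$, and no process is attached to such a solution. The distinction is familiar in finite dimensions \cite{Eb,KKR}. It matters here too: in the plane, uniqueness in $L^p$ fails for large $p$ (Proposition \ref{fail}).

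The proof has three steps. Step 1 shows that the Gibbs property forces the smoothed electric potential to grow at most logarithmically. In Step 2 we approximate the backward equation $\partial_t\vf=L\vf$ by a finite system in which a particle at $x$ has mobility $a(x)<1$. Distant particles are so slow that the force can be truncated. The price is the second-order error $L^{1-a}\vf$, where $L^a$ denotes the generator with mobility $a$. We control it by the choice $w=(1-a)^2/a$, for which
\begin{equation}\label{idea}
\jb{L^a\vf,L^w\vf}\ \ge\ \|L^{1-a}\vf\|^2-\text{first-order terms}.
\end{equation}
The Hessian of the Coulomb energy is not bounded below, but it enters \eqref{idea} only through a double commutator, which is two orders less singular. Step 3 glues finite systems in ten different balls to obtain a function in the domain of the closure $\bar L$.

Several ingredients have a history. Duality with an approximate backward equation is the usual route to such uniqueness theorems \cite{LS,Eb}; see \cite{BRR} for a degenerate Fokker--Planck equation treated by a weighted second-order estimate for the dual solution. Inequality \eqref{idea} is a version of the IMS localization formula \cite{CFKS} for the Witten Laplacian of Helffer and Sj\"ostrand \cite{HS}. In Step 1 we move one particle and average. This idea goes back to Lieb for ground states (see \cite{Le}) and was developed at positive temperature by Thoma \cite{Th}. We combine it with Caffarelli's nondegeneracy argument \cite{Ca}. Sharp logarithmic bounds on the potential of finite planar gases are proved in \cite{LLZ}.

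Section \ref{s2} introduces the Gibbs measures, and Section \ref{s3} contains Step 1. In Section \ref{s4} we deduce the main theorem from an approximation result, Theorem \ref{approx}. Its proof, which consists of Steps 2 and 3, fills Section \ref{s5}. The appendices contain a finite-dimensional core lemma, the existence of Gibbs measures, and the counterexample in $L^p$.

\subsection{Notation}
\textbf{Standard notation.} $B(y,r)$ is an open ball, $B_r=B(0,r)$, $\jb x=(1+|x|^2)^{1/2}$ and $x_{ij}=x_i-x_j$. We have $-\Delta g=\sigma_d\delta_0$, where $\sigma_d$ is the area of the unit sphere. We fix a smooth $\vartheta:\R\to[0,1]$ with $\vartheta=1$ on $(-\infty,\frac14]$ and $\vartheta=0$ on $[\frac12,\infty)$.

\noindent\textbf{Splitting of the potential.} Let $\varrho$ be a smooth radial probability density with $\{\varrho>0\}=B_1$, and put $g_1=g*\varrho$, $g_0=g-g_1$. Then $g_1$ is smooth, and by Newton's theorem $g_0\ge0$ and $g_0=0$ outside $B_1$.

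\noindent\textbf{Configurations.} A configuration $\gamma$ is a locally finite subset of $\R^d$, identified with its counting measure. $\Cy$ consists of the functions $F(\gamma(\xi_1),\dots,\gamma(\xi_k))$ with $F\in C_b^\infty(\R^k)$ and $\xi_i\in C_0^\infty(\R^d)$. $\E$ denotes expectation under $\mu$.

\section{The Coulomb gas and its Kolmogorov operator}\label{s2}

Fix $d\ge2$ and $\beta>0$. The neutralizing background has density one.

\begin{dfn}\label{state}
A probability measure $\mu$ on configurations is a \emph{Coulomb state} if the following hold.
\begin{enumerate}
\item[(C1)] There is a measurable map $\gamma\mapsto h\in L^1_{\rm loc}(\R^d)$ with $-\Delta h=\sigma_d(\gamma-dx)$ and the following property. For each $B=B_\rho$, the function $U=h-\sum_{x\in\gamma\cap B}g(\cdot-x)$ is a.s.\ determined, up to a constant, by $\omega=(\gamma(B),\gamma\setminus B)$. Given $\omega$, the $N=\gamma(B)$ points in $B$ have the law
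\begin{equation}\label{dlr}
m_\omega(dx)\propto\exp\Big(-\beta\sum_{i<j}g(x_{ij})-\beta\sum_iU(x_i)\Big)dx\quad\text{on }B^N.
\end{equation}
\item[(C2)] $\E\gamma(dx)\le C\,dx$.
\item[(C3)] $\liminf_{r\to\infty}r^{-1}\sup_{|y|\le r}\dist(y,\gamma)=0$ a.s.
\end{enumerate}
\end{dfn}

\begin{rem}\label{ex}
(C1) is the canonical DLR equation. (C2) and (C3) hold whenever $\mu$ is translation invariant, has finite intensity, and $\gamma\neq\emptyset$ a.s. For (C3), cover $B_r$ by $O(\ep^{-d})$ balls of radius $\ep r$, each of which is empty with probability $o(1)$. Coulomb states exist for all $d$ and $\beta$, since every limit point of the periodic Coulomb gas is one (Appendix \ref{aB}). For the bulk limits of the planar one-component plasma, the DLR equations and translation invariance are proved in \cite{Leb}. This covers the Ginibre process, for which see also \cite{BQ}.
\end{rem}

From now on $\mu$ is a Coulomb state. Put $\bar h=h*\varrho$ and $h^x=h-g(\cdot-x)$ for $x\in\gamma$. Then
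\begin{equation}\label{split}
h=\bar h+g_0*(\gamma-dx),\qquad -\Delta\bar h=\sigma_d(\varrho*\gamma-1).
\end{equation}
We define $L$ on $\Cy$ by \eqref{L}, with
\begin{equation}\label{b}
b(x,\gamma)=-\beta\nabla h^x(x)=-\beta\nabla\bar h(x)-\beta\sum_{y\in\gamma\setminus x}\nabla g_0(x-y).
\end{equation}
Remark \ref{sym} shows that this is the drift in \eqref{sde}.

\section{A logarithmic bound for the electric potential}\label{s3}

For $z\in\R^d$ and measurable $F\ge0$ we have
\begin{equation}\label{move}
\E\sum_{x\in\gamma}F(x,\gamma\setminus x)\,e^{-\beta(h^x(x+z)-h^x(x))}=\E\sum_{x\in\gamma}F(x-z,\gamma\setminus x).
\end{equation}
It suffices to check this when $F$ has bounded support in $x$. In a large ball, one particle given all the others has density proportional to $e^{-\beta h^x}$, and \eqref{move} is the substitution $x\mapsto x+z$.

\begin{prop}\label{pot}
There is a random variable $Z\ge1$ with $\mu(Z>t)\le Ce^{-t}$ such that a.s., after adding a constant to $h$,
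\begin{align*}
|\bar h(y)|+|\nabla\bar h(y)|+|\nabla^2\bar h(y)|+\gamma(B(y,1))&\le C(Z+\log\jb y),&&y\in\R^d,\\
\sum_{x'\in\gamma,\ 0<|x-x'|\le1}|x-x'|^{2-d}&\le C(Z+\log\jb x),&&x\in\gamma.
\end{align*}
The constant $C$ depends only on $d$, $\beta$ and the constant in {\rm(C2)}.
\end{prop}

\begin{proof}
By \eqref{move} and (C2), the variable
\[
\Xi=\sum_{x\in\gamma}\int\jb x^{-d-1}\jb y^{-d-1}e^{-\beta(h^x(y)-h^x(x))}dy
\]
has finite mean. Put $Z=1+\log_+\Xi$ and $\lambda(y)=Z+\frac12\log(K+|y|^2)$. The number $K\ge1$ is chosen below, and the constants before that choice do not depend on it. By Jensen's inequality for $\varrho(\cdot-y)$,
\[
h^x(x)\le (h^x*\varrho)(y)+C(\lambda(x)+\lambda(y)).
\]
Since $h^x*\varrho=\bar h-g_1(\cdot-x)$ and $|g_1|\le C(1+\log\jb\cdot)$, \eqref{split} gives
\begin{equation}\label{low}
\bar h(x)+\sum_{x'\in\gamma\setminus x}g_0(x-x')\le\bar h(y)+C_1(\lambda(x)+\lambda(y)),\qquad x\in\gamma,\ y\in\R^d.
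\end{equation}
The case $y=x$ yields the two bounds on $\gamma$. Hence $|\Delta\bar h|+|\nabla\Delta\bar h|\le C\lambda$. By \eqref{low} we can normalize $h$ so that $\inf(\bar h+C_1\lambda)=0$. Then $\bar h\ge-C_1\lambda$ everywhere and $\bar h\le C_1\lambda$ on $\gamma$.

Let $x$ be a particle nearest to $y$, and $D=|x-y|$. We claim that
\begin{equation}\label{up}
\bar h(y)\le C(D^2+\lambda(y)).
\end{equation}
For $D\le2$ this is Harnack's inequality in $B(y,3)$. Let $D>2$. Since $\Delta\bar h\le\sigma_d$, the mean of $\bar h$ over $B(x,2D)$ is at most $\bar h(x)+CD^2$. On that ball $\bar h\ge-C(\lambda(y)+D)$, and $\bar h$ is subharmonic in the smaller ball $B(y,D/2)$. This proves \eqref{up}.

Choose $C_2$ so that $v=\bar h-C_2\lambda\le0$ wherever $\dist(\cdot,\gamma)\le2$. On $\{v>0\}$ we have $\Delta v\ge\sigma_d-C_2d/K\ge\sigma_d/2$ if $K$ is large. Suppose $v(y_0)>0$, and apply the maximum principle to $v-\sigma_d|\cdot-y_0|^2/(4d)$ on $\{v>0\}\cap B(y_0,r)$. For every $r$ we obtain $y\in\partial B(y_0,r)$ with $v(y)\ge\sigma_dr^2/(4d)$. By \eqref{up}, $\dist(y,\gamma)\ge r/C$ for all large $r$, contrary to (C3). Thus $|\bar h|\le C\lambda$, and interior estimates bound the derivatives.
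\end{proof}

\begin{rem}\label{sym}
(i) In $\sum_xb(x,\gamma)\cdot\nabla\xi(x)$ the singular terms combine in pairs to $-\beta\nabla g_0(x-y)\cdot(\nabla\xi(x)-\nabla\xi(y))=O(|x-y|^{2-d})$. So $Lf$ has all moments for $f\in\Cy$. Integration by parts in \eqref{dlr} shows that $L$ is symmetric and nonpositive.

(ii) Let $K_R(x)=\vartheta(|x|/R)\,x/|x|^d$. Then $\Delta K_R-\sigma_d\nabla\delta_0$ is $O(R^{-d-1})$ and supported in $B_R$. Convolving with $h$ and using Proposition \ref{pot}, we find $b(x,\gamma)=\beta\lim_{R\to\infty}\sum_{y\in\gamma\setminus x}K_R(x-y)$.
\end{rem}

\begin{lem}\label{shell}
Let $S_1,\dots,S_{10}\subset B_{2n}$ be disjoint spherical shells of width $4\delta$. The probability that each contains a particle is at most $C(\delta n^{d+1})^{10}$.
\end{lem}

\begin{proof}
Since $\Delta h^x\le\sigma_d$, Jensen's inequality gives $1\le C\int_{B_1}e^{-\beta(h^x(x+z)-h^x(x))}dz$. By \eqref{move},
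\[
\E\sum_{x\in\gamma\cap S_k}F(\gamma\setminus x)\le C\delta\,\E\sum_{x\in\gamma\cap B_{2n+1}}F(\gamma\setminus x),\qquad F\ge0.
\]
Apply this successively to the ten variables in the sum over distinct $x_k\in\gamma\cap S_k$. The result is at most $C\delta^{10}\,\E\gamma(B_{2n+1})^{10}$, and Proposition \ref{pot} applies.
\end{proof}

\section{Essential self-adjointness and uniqueness of the dynamics}\label{s4}

\begin{theorem}\label{main}
Let $d\ge2$, $\beta>0$, and let $\mu$ be a Coulomb state. Then $(L,\Cy)$ is essentially self-adjoint in $L^2(\mu)$.
\end{theorem}

\begin{proof}
Since $L\le0$, it suffices to show that every $u\perp(1-L)\Cy$ vanishes. We have $\jb{u,\bar L\psi}=\jb{u,\psi}$ for $\psi\in D(\bar L)$. For $f\in\Cy$ take $T$, $\Phi^n$ and $\Rm^n$ from Theorem \ref{approx} below. Then
\[
\jb{u,\Phi^n_t}=\jb{u,\Phi^n_0}+\int_0^t\jb{u,\Phi^n_s}ds-\int_0^t\jb{u,\Rm^n_s}ds,
\]
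so $\jb{u,\Phi^n_T}\to e^T\jb{u,f}$. Hence $e^T|\jb{u,f}|\le\|u\|\,\|f\|$. As $\Cy$ is dense and $T>0$ does not depend on $f$, we get $u=0$.
\end{proof}

Let $P_t=e^{t\bar L}$. This is the Markov semigroup of the Friedrichs extension.

\begin{cor}
\begin{enumerate}
\item[\rm(i)] Let $(u_t)_{t\ge0}$ be measurable and locally bounded in $L^2(\mu)$, not necessarily nonnegative, with $\jb{u_t,f}=\jb{u_0,f}+\int_0^t\jb{u_s,Lf}ds$ for all $f\in\Cy$. Then $u_t=P_tu_0$.
\item[\rm(ii)] Every solution $(\gamma_t)$ of the martingale problem for $(L,\Cy)$ whose time marginals have densities locally bounded in $L^2(\mu)$ is a Markov process with semigroup $P_t$.
\end{enumerate}
\end{cor}

\begin{proof}
The equation in (i) extends to $f\in D(\bar L)$, so $s\mapsto\jb{u_s,P_{t-s}f}$ is constant. For (ii), apply (i) to the densities of $\E[G;\gamma_t\in\cdot\,]$, $t\ge s$, where $G$ is a bounded function of the path up to time $s$.
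\end{proof}

Theorem \ref{main} implies that $\Cy$ is a core for the generator of $P_t$ in $L^p(\mu)$ when $1\le p\le2$. Some restriction on $p$ is necessary.

\begin{prop}\label{fail}
Let $d=2$ and $\kappa=\sqrt{4+\beta^2/4}-\beta/2$. If $(2+\beta)/(2-\kappa)<p<\infty$, then $\Cy$ is not a core in $L^p(\mu)$. For $\beta=2$ the condition reads $p>3+\sqrt5$.
\end{prop}

The proof is in Appendix \ref{aC}. We do not decide the remaining exponents $p>2$.

\section{An approximation result for the backward equation}\label{s5}

\begin{theorem}\label{approx}
There is $T>0$ with the following property. For each $f\in\Cy$ there are $\Phi^n\in C([0,T];L^2(\mu))$ and $\Rm^n\in L^2(0,T;L^2(\mu))$ such that $\int_0^t\Phi^n_sds\in D(\bar L)$ and
\[
\bar L\int_0^t\Phi^n_sds=\Phi^n_t-\Phi^n_0+\int_0^t\Rm^n_sds,\qquad t\le T.
\]
Moreover $\Phi^n_0\to f$, $\Rm^n\to0$ and $\limsup_n\|\Phi^n_T\|\le\|f\|$.
\end{theorem}

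\subsection{The finite systems}

Let $n$ be large and put
\[
\delta=n^{-8(d+1)},\qquad\alpha=\delta^{32d},\qquad\rho_k=n+\log(1/\alpha)+3k\quad(1\le k\le10).
\]
Define $w_0$ and $a_0:\R^d\to(0,1)$ by
\[
w_0(x)=n^{-1/4}\jb x^{d-1/2}\big(1+e^{\jb x-n}\big),\qquad (1-a_0)^2=a_0w_0.
\]
Then $a_0\le1/w_0$ and $|\nabla\log a_0|\le|\nabla\log w_0|\le C$. Also $w_0\ge1/\alpha$ for $|x|\ge\rho_1-3$, and $w_0/a_0\le n^C$ on $B_{\rho_{10}}$.

Fix $k$ and write $\rho=\rho_k$, $B=B_\rho$. Let $\zeta(x)=\zeta_0((\rho-|x|)/\delta)$, where $\zeta_0$ is smooth and nondecreasing, $\zeta_0(s)=s$ near $0$, and $\zeta_0(s)=1$ for $s\ge\frac14$. On $B$ put
\[
a=\zeta^2a_0,\qquad w=\zeta^2w_0,\qquad c=\sqrt{aw}=\zeta^2(1-a_0).
\]
Call $\omega=(N,\gamma\setminus B)$ \emph{admissible} if $\dist(\gamma\setminus B,\partial B)\ge\delta$. Let $\E_k$ be the expectation restricted to this event, which contains
\[
A_k=\{\dist(\gamma,\partial B_{\rho_k})\ge\delta\}.
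\]

Fix an admissible $\omega$ and work on $B^N$ with $m=m_\omega$. Write $a_i=a(x_i)$, and likewise for other functions. The logarithmic derivative of $m$ in $x_i$ is $b_i=b(x_i,\gamma)$. We set
\[
\dv_mV=\sum_i(\dv_iV_i+b_i\cdot V_i),\qquad L^a\vf=\dv_m\big((a_i\nabla_i\vf)_i\big),\qquad\Gamma^a(\vf)=\sum_ia_i|\nabla_i\vf|^2,
\]
and use the same notation for other weights; $\Gamma$ has weight one. By \eqref{b}, $b_i=s_i+F(x_i)+O(x_i)$, where
\[
s_i=-\beta\sum_{j\ne i}\nabla g_0(x_{ij}),\qquad F=-\beta\nabla\bar h,\qquad O=-\beta\sum_{y\in\gamma\setminus B}\nabla g_0(\cdot-y).
\]
Let $h_n$ solve $-\Delta h_n=\sigma_d(\sum_i\varrho(\cdot-x_i)-1)$ in $B_n$ with zero boundary values. Take $\chi\in C_0^\infty(B_{n-1})$ equal to $1$ on $B_{n-2}$, with derivatives bounded uniformly in $n$. Put
\[
F_n=-\beta\chi\nabla h_n,\qquad b^n_i=s_i+F_n(x_i),\qquad e=F_n-F-O,\qquad X_i=a_ie(x_i).
\]
Our approximating operator is
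\[
\A\vf=\sum_i\big(\dv_i(a_i\nabla_i\vf)+a_ib_i^n\cdot\nabla_i\vf\big)=L^a\vf+X\cdot\nabla\vf.
\]

We realize $L^a$ as the Friedrichs extension from $C_0^\infty(B^N)$. For fixed $\omega$ the function $|X|_a^2=\sum_i|X_i|^2/a_i$ is bounded. So $\A$, with domain $D(L^a)$, generates an analytic semigroup, which obeys the maximum principle. For large $n$, the function $f\in\Cy$ depends only on $\gamma\cap B$ and lies in $D(L^a)$ (Appendix \ref{aA}). Put
\[
\vf_t=\vf^k_t=e^{t\A}f,\qquad|\vf_t|\le\|f\|_\infty.
\]
For given $N$, the coefficients of $\A$ do not depend on $\omega$, and the measures $m_\omega$ have smooth positive densities on $\bar B^N$ with respect to each other. Hence $\vf^k_t$ is a function of $\gamma\cap B$ alone.

All estimates will be in terms of
\[
Y=\log n+\max_{\bar B_{2n}}|\bar h-\bar h(0)|+\max_{\bar B_{2n}}\varrho*\gamma+\max_i\sum_{j\ne i}\big(|x_{ij}|^{2-d}-1\big)_+.
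\]
Unit balls in $B_{2n}$ contain at most $CY$ points, so $N\le Cn^dY$. By interior estimates, $|\nabla\bar h|+|\nabla^2\bar h|\le CY$ on $B$. Also $|\nabla_iY|\le CY^2$ a.e. For fixed $\omega$, $Y$ is bounded if $d=2$ and has all moments under $m$ if $d\ge3$. Proposition \ref{pot} gives $Y\le C(Z+\log n)$.

Let $M$ be a large number and $G=\{Y\le2M\log n\}$. Constants $C$ do not depend on $n,\omega,M,f$, while constants $C'$ may depend on $M$ and $f$. We call a quantity \emph{negligible} if it is at most $C'n^{C-M/C}$. For instance, $n^C\E[Y^C;Y>M\log n]$ is negligible. Only finitely many such quantities occur, and we fix $M$ so that all are at most $C'/n$.

\subsection{Proof of Theorem \ref{approx}}

\begin{claim}\label{c1}
We have
\begin{equation}\label{X}
|X|_a^2+|\dv_mX|\le Cn^{-1/5}Y^3,\qquad|\nabla_iX_i|+|X_i|\,|\nabla\log w_i|\le CY.
\end{equation}
For $i\ne j$, both $|\nabla_j[F(x_i)]|$ and $|\nabla_j[F_n(x_i)]|$ are at most $C\jb{x_{ij}}^{-d}$. The latter vanishes unless $x_i,x_j\in B_{n+1}$.
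\end{claim}

\begin{proof}
The bound for $F$ follows from $|\nabla^2g_1|\le C\jb\cdot^{-d}$. The bound for $F_n$ follows from the classical estimates $|\nabla_xG_n(x,z)|\le C|x-z|^{1-d}$ and $|\nabla_x\nabla_zG_n(x,z)|\le C|x-z|^{-d}$ for the Green function of $B_n$. Use the first when $|x_{ij}|\le2$, and the second, after an integration by parts, otherwise.

In \eqref{X}, any term containing $O$ or $\nabla\zeta$ is located where $a_0\le\alpha$. We have $|O|+|\nabla O|\le CY\delta^{-d}$ and $|\nabla\zeta|\le C/\delta$. In the computation below, such terms therefore contribute at most $CNY^2\alpha\delta^{-2d-1}\le CY^3/n$ to the first estimate and at most $CY\alpha\delta^{-d-1}$ to the second. We omit them.

Let $D(x)=1+(n-|x|)_+$. The function $q=\bar h-\bar h(0)-h_n$ is harmonic in $B_n$ and bounded by $Y$. Its derivative with respect to a source $x_j$ is harmonic and bounded by $C$. Since $F_n-F=\beta((1-\chi)\nabla\bar h+\chi\nabla q)$, we get
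\[
|F_n-F|+|\nabla(F_n-F)|+|\partial_{x_j}(F_n-F)|\le CY/D.
\]
So the field $ae$ and these derivatives of it are at most $CYa_0(x)/D(x)$ on $B\cap B(x,1)$. This gives the second estimate. For the first, write
\[
\sum_is_i\cdot X_i=-\beta\sum_{i<j}\nabla g_0(x_{ij})\cdot\big((ae)(x_i)-(ae)(x_j)\big).
\]
It follows that
\[
|X|_a^2+|\dv_mX|\le CY^2\sum_i\frac{a_0(x_i)}{D(x_i)}\le CY^3\int\frac{dx}{w_0D}\le CY^3n^{-1/4}\log n.\qedhere
\]
\end{proof}

\begin{claim}\label{c2}
For $\psi\in C_0^\infty(B^N)$, with norms and inner products in $L^2(m)$,
\begin{equation}\label{key}
\jb{\A\psi,L^w\psi}\ge\|L^c\psi\|^2-C\int\big(Y+n^{-1/5}Y^3\big)\Gamma^w(\psi)\,dm.
\end{equation}
\end{claim}

\begin{proof}
For smooth compactly supported vector fields, two integrations by parts give
\begin{equation}\label{boch}
\int\dv_mV\,\dv_mV'\,dm=\int\big(\operatorname{tr}(\nabla V\,\nabla V')-V'\cdot(\nabla b)V\big)dm.
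\end{equation}
Collisions do not contribute: the boundary terms on $|x_{ij}|=\ep$ are $O(\ep^\beta)$ if $d=2$ and exponentially small if $d\ge3$.

Put $v_i=\nabla_i\psi$ and $\eta=\frac12\log(w/a)$. Apply \eqref{boch} to the pair $(a_iv_i)$, $(w_iv_i)$, and subtract the same identity for $(c_iv_i)$, $(c_iv_i)$. Since $aw=c^2$ and $a\nabla w+w\nabla a=2c\nabla c$, all terms containing $\nabla_i\nabla_i\psi$ or $\nabla_ib_i$ cancel. What remains is
\begin{equation}\label{ims}
\begin{split}
\jb{L^a\psi,L^w\psi}-\|L^c\psi\|^2=\int\Big(&\sum_{i\ne j}(a_iw_j-c_ic_j)\big(|\nabla_i\nabla_j\psi|^2-v_j\cdot(\nabla_jb_i)v_i\big)\\
&-\sum_ic_i^2(\nabla\eta_i\cdot v_i)^2\Big)dm.
\end{split}
\end{equation}
After symmetrization in $i$ and $j$, the coefficient $a_iw_j-c_ic_j$ becomes
\[
\kappa_{ij}=c_ic_j(\cosh(\eta_i-\eta_j)-1)\ge0.
\]
So the second derivatives of $\psi$ may be dropped. Two more integrations by parts give
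\[
\jb{X\cdot\nabla\psi,L^w\psi}=\int\Big(-\sum_{i,j}w_j\,v_j\cdot(\nabla_jX_i)v_i+\frac12\sum_j|v_j|^2\big(w_j\dv_mX+X_j\cdot\nabla w_j\big)\Big)dm.
\]
We add this to \eqref{ims}. The terms with a single index are bounded as required, by \eqref{X}, $|\nabla\eta|\le C$ and $c^2\le w$. It remains to show that
\[
\Big|\sum_{i\ne j}v_j\cdot\big(a_iw_j\nabla_jb_i^n-c_ic_j\nabla_jb_i\big)v_i\Big|\le CY\,\Gamma^w(\psi).
\]
We treat $s_i$, $F$ and $F_n$ in turn.

The part $s_i$ is common to both drifts, and $\nabla_js_i=\beta\nabla^2g_0(x_{ij})$ is symmetric in $i,j$. Its coefficient is therefore $\kappa_{ij}\le Cc_ic_j|x_{ij}|^2$. Its contribution is at most
\[
C\sum_{i\ne j,\ |x_{ij}|\le1}|x_{ij}|^{2-d}c_i^2|v_i|^2\le CY\,\Gamma^w(\psi).
\]

Testing the second equation in \eqref{split} against a bump function gives $\gamma(B(x,r))\le C(r^d+Yr^{d-2})$ for $x\in B$ and $1\le r\le n/4$. Summing over dyadic scales, we obtain
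\begin{equation}\label{schur}
\sum_i\jb{x-x_i}^{-d}\le C(\log n+Y)\le CY,\qquad x\in B.
\end{equation}
By Claim \ref{c1} and $2c_ic_j|v_i||v_j|\le w_i|v_i|^2+w_j|v_j|^2$, this bounds the contribution of $F$.

For $F_n$ we have $x_i,x_j\in B_{n+1}$, where $w$ is comparable to $n^{-1/4}\jb x^{d-1/2}$. Use $a\le1$ and
\[
2w_j|v_i||v_j|\le w_i|v_i|^2+(w_j/w_i)\,w_j|v_j|^2.
\]
The first term is covered by \eqref{schur}, and so is the second when $\jb{x_i}\ge\jb{x_j}/2$. The other indices $i$ give
\[
\sum_{\jb{x_i}<\jb{x_j}/2}\frac{w_j}{w_i}\jb{x_{ij}}^{-d}\le C\jb{x_j}^{-1/2}\sum_{\jb{x_i}<\jb{x_j}}\jb{x_i}^{1/2-d}\le CY.\qedhere
\]
\end{proof}

\begin{claim}\label{c3}
There is $T\in(0,1]$, independent of $n$ and $f$, such that
\begin{gather}
\E_k\vf_T^2+\int_0^T\E_k\Gamma^a(\vf_t)\,dt\le\|f\|^2+o(1),\label{e1}\\
\int_0^T\E_k\big[Y^4(\Gamma^a+\Gamma^w)(\vf_t);G^c\big]dt\ \text{ is negligible},\label{e2}\\
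\sup_{t\le T}\E_k\Gamma^w(\vf_t)+\int_0^T\E_k(L^c\vf_t)^2dt\le C'n^{-1/8}.\label{e3}
\end{gather}
\end{claim}

\begin{proof}
For bounded Lipschitz $\Theta$, testing $\partial_t\vf=\A\vf$ with $\Theta^2\vf$ gives
\[
\frac d{dt}\int\Theta^2\vf_t^2\,dm+\int\Theta^2\Gamma^a(\vf_t)\,dm\le C'\int\big(\Gamma^a(\Theta)+\Theta^2|X|_a^2\big)dm.
\]
The choice $\Theta=1$ and \eqref{X} yield \eqref{e1}. Truncations of $\Theta=(Y-M\log n)_+^2$ yield \eqref{e2}, since $w\le n^Ca$. Both hold for every $T\le1$.

Next we extend \eqref{key} to $\vf_t$. Let $\psi_\nu\to\vf_t$ be the approximations from Lemma \ref{core}. Then
\[
\int Y^3\,\Gamma^a(\psi_\nu-\vf_t)\,dm\to0.
\]
For $d=2$ this holds because $Y$ is bounded. For $d\ge3$ it follows by interpolation, because \eqref{cac} with truncations of $\Theta=Y^2$ bounds $\int Y^4\Gamma^a(\psi_\nu)dm$ uniformly in $\nu$.

Identity \eqref{ims} holds for any two weights that are $\zeta^2$ times a smooth positive function on $\bar B$, with $c$ replaced by their geometric mean. Apply it to $w$ and $\Lambda a-w$, with $\Lambda$ large. Its right side is at least $-C_{n,\omega}\int Y\Gamma^a(\psi)dm$, so
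\[
\|L^w\psi\|^2\le\Lambda^2\|L^a\psi\|^2+C_{n,\omega}\int Y\Gamma^a(\psi)\,dm.
\]
The same is true for $c$. Thus $L^w\psi_\nu$ and $L^c\psi_\nu$ converge in $L^2(m)$, and \eqref{key} holds for $\vf_t$.

By analyticity, $\frac d{dt}\int\Gamma^w(\vf_t)dm=-2\jb{\A\vf_t,L^w\vf_t}$ for $t>0$. On $G$ we have $Y+n^{-1/5}Y^3\le3M\log n$ for large $n$. Hence
\[
\frac d{dt}\int\Gamma^w(\vf_t)\,dm+2\|L^c\vf_t\|^2\le CM\log n\int\Gamma^w(\vf_t)\,dm+C\int_{G^c}Y^3\Gamma^w(\vf_t)\,dm.
\]
Apply Gronwall's lemma and average over $\omega$. Since $\E\Gamma^w(f)\le C'n^{-1/4}$, \eqref{e2} shows that the left side of \eqref{e3} is at most $C'n^{CMT-1/4}$. We choose $T$ with $CMT\le\frac18$.
\end{proof}

\begin{claim}\label{c4}
For $k<l$ and $t\le T$, the quantity $\E[(\vf^l_t-\vf^k_t)^2;A_k\cap A_l]$ is at most $C'\alpha^{1/2}\delta^{-2d}n^{d+1}$ plus a negligible term.
\end{claim}

\begin{proof}
We work in the system of radius $\rho_l$. Let $\Theta$ be a Lipschitz function of $\dist(\gamma,\partial B_{\rho_k})$ which is $1$ on $A_k$ and $0$ when this distance is at most $\delta/2$. We can arrange that $\Gamma^a(\Theta)\le C\alpha\delta^{-2}$.

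On $\{\Theta>0\}$, the particles in $B_{\rho_k}$ have the same mobility and the same field $F_n$ in both systems. So there $\partial_t\vf^k=\A\vf^k-X'\cdot\nabla\vf^k$, where
\[
X'_i=-\beta a_i\one_{\{\Theta>0\}}\one_{B_{\rho_k}}(x_i)\sum_{x_j\notin B_{\rho_k}}\nabla g_0(x_{ij}),\qquad|X'|_a^2\le C\alpha\delta^{-2d}n^dY^3.
\]
By Lemma \ref{core} this holds weakly, also across collisions. The difference $\psi=\vf^l-\vf^k$ is bounded, vanishes at $t=0$, and satisfies $\partial_t\psi=L^a\psi+(X-X')\cdot\nabla\psi+X'\cdot\nabla\vf^l$ on $\{\Theta>0\}$. Testing with $\Theta^2\psi$ gives
\[
\frac d{dt}\int\Theta^2\psi^2dm\le C\int\Theta^2\psi^2|X|_a^2\,dm+C'\int\big(\Gamma^a(\Theta)+|X'|_a^2+|X'|_a\Gamma^a(\vf^l)^{1/2}\big)dm.
\]
Average over admissible $\omega$. On $G$ we have $|X|_a\le1$, and the part of the first term on $G^c$ is negligible. Now use \eqref{e1} and Gronwall's lemma.
\end{proof}

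The function $\vf^k$ jumps when a particle crosses $\partial B_{\rho_k}$, so we switch between the ten systems. Choose smooth $\xi_k:\R^d\to[0,1]$, equal to $1$ within distance $\delta$ of $\partial B_{\rho_k}$ and supported at distance less than $2\delta$, with $|\nabla^j\xi_k|\le C\delta^{-j}$ for $j=1,2$. Put
\[
\Theta_k=\vartheta(\gamma(\xi_k)),\qquad\theta_k=\Theta_k\prod_{l<k}(1-\Theta_l),\qquad\theta_0=\prod_{l=1}^{10}(1-\Theta_l).
\]
These functions belong to $\Cy$, and $\sum_{k=0}^{10}\theta_k=1$. For $k\ge1$, $\theta_k$ and its derivatives vanish outside $A_k$. As in Remark \ref{sym}(i),
\begin{equation}\label{Lth}
\|L\theta_k\|_{L^4(\mu)}\le C\delta^{-2}n^{d+1},\qquad 0\le k\le10.
\end{equation}
Define $\Phi^n=\sum_{k=1}^{10}\theta_k\vf^k$ and $\Rm^n=\sum_{k=1}^{10}R^k$, where
\[
R^k=\theta_k\big(L^c\vf^k-X\cdot\nabla\vf^k\big)+2\Gamma(\theta_k,\vf^k)+\vf^kL\theta_k.
\]
The gradient of $\theta_k$ involves only particles at which $w_0\ge1/\alpha$, and $\zeta=1$ near all particles in $B$ on $A_k$. Hence
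\[
(X\cdot\nabla\vf^k)^2\le Cn^{-1/5}Y^3\Gamma^a(\vf^k),\qquad\Gamma(\theta_k,\vf^k)^2\le C\alpha\delta^{-2}n^dY\,\Gamma^w(\vf^k).
\]
Splitting into $G$ and $G^c$, we obtain from Claim \ref{c3} that
\begin{equation}\label{Rk}
R^k-\vf^kL\theta_k\to0\quad\text{in }L^2(0,T;L^2(\mu)).
\end{equation}

\begin{claim}\label{c5}
The function $\int_0^t\theta_k\vf^k_sds$ lies in $D(\bar L)$, and $\bar L$ maps it to $\theta_k(\vf^k_t-f)+\int_0^tR^k_sds$.
\end{claim}

\begin{proof}
Fix $n$ and $N$, on which the constants in this proof may depend. We first show that, uniformly in $\omega$,
\begin{equation}\label{dens}
\frac{dm_\omega}{dx}\Big(1+\sum_i|\nabla U(x_i)|^2\Big)\le C\exp\Big(-\beta\sum_{i<j}g(x_{ij})\Big)\quad\text{on }\bar B_{\rho-\delta}^N.
\end{equation}
The function $V=-\beta(U-\sigma_d|x|^2/(2d))$ is harmonic in $B$. Let $V_*$ be its maximum on $\bar B_{\rho-\delta/2}$. The gradient estimate for nonnegative harmonic functions gives $|\nabla V|\le C(V_*-V)$ on $\bar B_{\rho-\delta}$. So $e^V(1+|\nabla V|^2)\le Ce^{V_*}$ there. Since $e^V$ is subharmonic, its mean over each sphere of radius in $(\rho-\delta/4,\rho)$ is at least $e^{V_*}/C$. Placing the particles in $N$ separated shells, we see that the normalizing constant is at least $e^{NV_*}/C$. This proves \eqref{dens}.

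Let $\one_N$ be the indicator of $\{\gamma(B)=N\}$, and let $\psi\in C_0^\infty(B^N)$ be symmetric. Approximate $\psi$ in $C^2(\bar B^N)$ by symmetric polynomials. These are polynomials in power sums $\sum_iP(x_i)$, with $P$ a monomial. On $A_k$, each power sum, including $\gamma(B)$, has the form $\gamma(\xi)$ with $\xi\in C_0^\infty(B)$. The power sums are bounded when $\gamma(B)=N$. So $\one_N\theta_k$ times such a polynomial belongs to $\Cy$. By \eqref{dens}, $\one_N\theta_k\psi\in D(\bar L)$, and $\bar L$ acts on it by the product rule.

On $A_k$ we have $L\psi=L^a\psi+L^c\psi$, because $a+c=\zeta^2$. Take the approximations $\psi_\nu\to\vf^k_s$ from the proof of Claim \ref{c3} for one admissible $\omega$. A change of $\omega$ changes only $U$. So \eqref{dens} shows that $\one_N\theta_k\psi_\nu$ converges in the graph norm of $\bar L$. Therefore
\[
\bar L(\one_N\theta_k\vf^k_s)=\one_N(\theta_k\partial_s\vf^k_s+R^k_s).
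\]
Integrate in $s$ and sum over $N$. This is allowed because $\bar L$ is closed, $\vf^k$ is bounded and $R^k$ is square integrable.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{approx}]
Claim \ref{c5} gives the asserted identity. Let $\vf^*=\vf^k$ for the least $k$ with $\gamma\in A_k$, and $\vf^*=0$ if there is none. Since $\sum_{k=0}^{10}L\theta_k=0$,
\[
\sum_{k=1}^{10}\vf^kL\theta_k=\sum_{k=1}^{10}(\vf^k-\vf^*)L\theta_k-\vf^*L\theta_0.
\]
By Claim \ref{c4}, \eqref{Lth} and H\"older's inequality, the sum on the right has $L^2(\mu)$-norm at most $C'\alpha^{1/8}\delta^{-d/2-2}n^{2(d+1)}$ plus a negligible term. This tends to zero. The function $L\theta_0$ vanishes unless all ten shells $\{\dist(\cdot,\partial B_{\rho_k})<2\delta\}$ are occupied. By Lemma \ref{shell},
\[
\|\vf^*L\theta_0\|\le C'(\delta n^{d+1})^{10/4}\,\delta^{-2}n^{d+1}=C'n^{-(d+1)/2}.
\]
Together with \eqref{Rk}, this shows that $\Rm^n\to0$.

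Finally, $|\Phi^n|\le\|f\|_\infty$, and $\Phi^n=\vf^1$ on the event $\{\Theta_1=1\}\subset A_1$, whose probability tends to one by (C2). So $\Phi^n_0\to f$, and \eqref{e1} gives $\limsup_n\|\Phi^n_T\|\le\|f\|$.
\end{proof}

\appendix
\section{A core for the finite systems}\label{aA}

Here $n$ and an admissible $\omega$ are fixed, and constants may depend on them. For bounded $\psi\in D(L^a)$ and bounded Lipschitz $\Theta$, testing with $\Theta^2\psi$ gives
\begin{equation}\label{cac}
\int\Theta^2\Gamma^a(\psi)\,dm\le4\|\psi\|_\infty^2\int\Gamma^a(\Theta)\,dm+2\|\psi\|_\infty\int\Theta^2|L^a\psi|\,dm.
\end{equation}

\begin{lem}\label{core}
Every bounded symmetric $\vf\in D(L^a)$ is the limit in graph norm of symmetric functions $\psi_\nu\in C_0^\infty(B^N)$. If $d\ge3$, these can be taken uniformly bounded.
\end{lem}

\begin{proof}
We use $L^a(\chi\vf)=\chi L^a\vf+2\Gamma^a(\chi,\vf)+\vf L^a\chi$ and the fact that $b\in L^2(m)$. For $\chi_\nu=\prod_i\vartheta(-\nu^{-1}\log(\rho-|x_i|))$ we have $\Gamma^a(\chi_\nu)\le C\nu^{-2}$ and $|L^a\chi_\nu|\le C\nu^{-1}(1+|b|)$, since $a$ vanishes quadratically on $\partial B$. So we may assume that $\vf$ has compact support. The same cutoffs show that $C^\infty(\bar B^N)\subset D(L^a)$.

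Let $d\ge3$. The integral of $1+|b|^2$ over $\{\min|x_{ij}|\le\ep\}$ vanishes faster than any power of $\ep$. By \eqref{cac}, so does that of $\Gamma^a(\vf)$. Hence we can cut off the collisions. The resulting function is in $W^{2,2}$ by elliptic regularity, and we mollify it.

Let $d=2$. Let $\mathcal N_\ep$ be the set where two different pairs of particles both have distance at most $\ep$. The difference vectors of two different pairs are independent coordinates. Hence $m(\mathcal N_\ep)\le C\ep^{4+2\beta}$ and $\int_{\mathcal N_\ep}|b|^2dm\le C\ep^{2+\beta}$. By \eqref{cac}, also $\int_{\mathcal N_\ep}\Gamma^a(\vf)dm\le C\ep^{2+\beta}$. A cutoff at scale $\ep$ therefore reduces us to the case where at most one pair collides at each point of the support.

Away from collisions we use elliptic regularity again. By a partition of unity, it remains to treat a function $\vf$ supported near a point with $x_1=x_2$ and invariant under their exchange. Choose linear coordinates $(z,y)\in\R^2\times\R^{2N-2}$, with $z=re^{i\theta}$ proportional to $x_1-x_2$, in which the principal part at this point is $\Delta$. The model operator is
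\[
L_0=\Delta+\beta r^{-1}\partial_r\quad\text{in }L^2(r^\beta dz\,dy),
\]
acting on the space $\mathcal S$ of test functions that are even in $z$. We need two facts about it.

\emph{(a) $\|\nabla^2\psi\|+\|r^{-1}\nabla\psi\|\le C\|L_0\psi\|$ on $\mathcal S$.} With $P=\psi_r/r$ and $Q=\psi_\theta/r^2$, \eqref{boch} gives
\[
\|L_0\psi\|^2=\|\nabla^2\psi\|^2+\beta\|P\|^2-\beta\|Q\|^2.
\]
In polar coordinates $|\nabla^2\psi|^2\ge2(\partial_r(rQ))^2+(P+Q_\theta)^2$. Hardy's inequality reads $\|\partial_ru\|\ge\frac\beta2\|u/r\|$. Evenness gives $\|Q_\theta\|\ge2\|Q\|$. Since $\beta P^2+(P+Q_\theta)^2\ge\frac\beta{1+\beta}Q_\theta^2$, we obtain
\[
\|L_0\psi\|^2\ge\beta\Big(\frac\beta2+\frac4{1+\beta}-1\Big)\|Q\|^2\ge\beta\|Q\|^2.
\]
So $\|\nabla^2\psi\|^2\le2\|L_0\psi\|^2$, and Hardy's inequality completes (a).

\emph{(b) $(L_0,\mathcal S)$ is essentially self-adjoint in the even functions.} By the theorem on tensor sums \cite[Theorem VIII.33]{RS}, we may drop the variable $y$. Let $u\perp(1-L_0)\mathcal S$. Its $j$-th Fourier mode solves a Bessel equation and is square integrable at infinity. So it is a multiple of $r^{-\beta/2}K_\nu(r)$, where $\nu^2=\beta^2/4+j^2$. For $j\neq0$ this function is not square integrable at $0$. For $j=0$ it has nonzero flux at $0$, which is excluded by testing against a radial function equal to $1$ near $0$. Hence $u=0$.

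Extend the mobility from a small neighbourhood of the point so that it stays close to its value there, keeping the symmetry. By (a), the resulting divergence form operator $\tilde L$ with weight $r^\beta$ is a perturbation of $L_0$ with small relative bound. By (b), $\Lambda-\tilde L$ maps $D(\bar L_0)$ onto the even functions in $L^2$ when $\Lambda$ is large. The smooth factor in $m$ contributes only a bounded drift, so $(\Lambda-\tilde L)\vf\in L^2$ weakly. Uniqueness of weak solutions gives $\vf\in D(\bar L_0)$. By (a), approximations from $\mathcal S$, multiplied by a fixed cutoff, converge in the graph norm of $L^a$. Finally we sum the pieces and average over permutations.
\end{proof}

\section{Existence of Coulomb states}\label{aB}

Let $G_\ell$ solve $-\Delta G_\ell=\sigma_d(\delta_0-\ell^{-d})$ on the torus of integer side $\ell$, normalized by $(G_\ell-g)(0)=0$. By scaling, $G_\ell-g$ is bounded on the centred period cell uniformly in $\ell$, and tends to zero locally uniformly. Take $\ell^d$ points with density proportional to $\exp(-\beta\sum_{i<j}G_\ell(x_{ij}))$. Let $\gamma$ be their periodic extension and $h=\sum_iG_\ell(\cdot-x_i)$.

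Then $-\Delta h=\sigma_d(\gamma-dx)$, the intensity is one, and (C3) holds. Identity \eqref{move} holds for $F=F(x)$ with $h^x=h-G_\ell(\cdot-x)$. Since $|G_\ell*\varrho|\le C(1+\log\jb\cdot)$, the proof of Proposition \ref{pot} applies uniformly in $\ell$. So the pairs $(\gamma,\bar h-\bar h(0))$ are tight, with the vague and the locally uniform topology.

In any limit, $\gamma$ is translation invariant with intensity at most one, and $\bar h$ grows at most logarithmically and satisfies the second equation in \eqref{split}. In particular $\gamma\ne\emptyset$. Define $h$ by \eqref{split}. On the torus, the conditional law of the points in a ball $B$ is \eqref{dlr} with $G_\ell$ in place of $g$. The function $e^{-\beta U}|_{\bar B}$, up to a constant factor, depends continuously on $(\gamma,\bar h)$ when $\gamma(\partial B)=0$, which holds a.s. Hence in the limit \eqref{dlr} is the conditional law given $\omega$ and $U$ modulo constants. In particular $\gamma$ is simple.

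Finally, $U*\varrho$ grows at most logarithmically and $\Delta U$ is determined by $\gamma\setminus B$. By Liouville's theorem, $U$ is determined by $\gamma\setminus B$ up to a constant. Likewise $h$ is determined by $\gamma$. This proves (C1), and Remark \ref{ex} gives (C3).

\section{Proof of Proposition \ref{fail}}\label{aC}

Take $\xi\in C_0^\infty(\R^2)$ with $0\le\xi\le1$ and $\xi=1$ on $B_3$. Writing $x-y=re^{i\theta}$, put
\[
\psi_s(\gamma)=\vartheta(\gamma(\xi)-2)\sum_{\{x,y\}\subset\gamma}\vartheta(|x+y|)\,\vartheta(r)\,r^s\cos2\theta.
\]
Where $\psi_s\neq0$, the ball $B_3$ contains exactly two points, both in $B_1$. This event has positive probability by (C1). By \eqref{dens}, the pair has conditional density at most $Cr^\beta$.

The exponents $s=\kappa$ and $s=-\kappa-\beta$ solve $s(s+\beta)=4$. So $r^s\cos2\theta$ is annihilated by $\Delta+\beta r^{-1}\partial_r$. The remaining drift of $x-y$ is $O(Zr)$. Hence, off the collision set, $|L\psi_s|\le CZ^Cr^s$.

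Let $L_p$ be the generator in $L^p(\mu)$. Green's formula for $\psi_\kappa$ and $f\in\Cy$ has no boundary term at $r=0$. So $\psi_\kappa\in D(L^*)=D(\bar L)$, and therefore $\psi_\kappa\in D(L_p)$. Put $u=\psi_{-\kappa-\beta}$. The assumption on $p$ says that $p'(\kappa+\beta)<2+\beta$. Thus $u$ and the pointwise expression $Lu$ belong to $L^{p'}(\mu)$, and
\[
J(\vf)=\E[u\,L_p\vf-\vf\,Lu]
\]
is continuous in the graph norm.

For $\vf\in\Cy$ or $\vf=\psi_\kappa$, Green's formula expresses $J(\vf)$ as a constant times the limit, as $r\to0$, of
\[
r^{1+\beta}\int_0^{2\pi}(u\,\partial_r\vf-\vf\,\partial_ru)\,e^{-\beta U(x)-\beta U(y)}\,d\theta,
\]
normalized as in \eqref{dlr} and integrated over the other variables. For $\vf\in\Cy$, both $\vf$ and the exponential are smooth and even in $x-y$. They are therefore constant in $\theta$ up to $O(r^2)$, and $\partial_r\vf=O(r)$. Since $\cos2\theta$ has mean zero, the integral is $O(r^{2-\kappa})$, and $J(\vf)=0$. For $\vf=\psi_\kappa$ the limit is a positive multiple of $2\kappa+\beta$. So $\psi_\kappa$ is not in the graph closure of $\Cy$.\hfill$\Box$

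\begin{thebibliography}{99}\small
\bibitem{AKR1} S. Albeverio, Yu.\,G. Kondratiev, M. R\"ockner, Analysis and geometry on configuration spaces, \emph{J. Funct. Anal.} 154 (1998).
\bibitem{AKR2} S. Albeverio, Yu.\,G. Kondratiev, M. R\"ockner, Analysis and geometry on configuration spaces: the Gibbsian case, \emph{J. Funct. Anal.} 157 (1998).
\bibitem{BRR} V. Barbu, M. Rehmeier, M. R\"ockner, $p$-Brownian motion and the $p$-Laplacian, arXiv preprint (2024).
\bibitem{BQ} A.\,I. Bufetov, Y. Qiu, Conditional measures of generalized Ginibre point processes, \emph{J. Funct. Anal.} 272 (2017).
\bibitem{Ca} L.\,A. Caffarelli, The obstacle problem revisited, \emph{J. Fourier Anal. Appl.} 4 (1998).
\bibitem{CPY} V. Choi, Y.\,M. Park, H.\,J. Yoo, Dirichlet forms and Dirichlet operators for infinite particle systems: essential self-adjointness, \emph{J. Math. Phys.} 39 (1998); erratum, arXiv:1001.0938.
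\bibitem{CFKS} H.\,L. Cycon, R.\,G. Froese, W. Kirsch, B. Simon, \emph{Schr\"odinger Operators}, Springer, 1987.
\bibitem{Eb} A. Eberle, \emph{Uniqueness and Non-Uniqueness of Semigroups Generated by Singular Diffusion Operators}, Lecture Notes in Math. 1718, Springer, 1999.
\bibitem{HS} B. Helffer, J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, \emph{J. Stat. Phys.} 74 (1994).
\bibitem{KOT} Y. Kawamoto, H. Osada, H. Tanemura, Uniqueness of Dirichlet forms related to infinite systems of interacting Brownian motions, arXiv:1711.07796.
\bibitem{KKR} Yu.\,G. Kondratiev, A.\,Yu. Konstantinov, M. R\"ockner, Uniqueness of diffusion generators for two types of particle systems with singular interactions, \emph{J. Funct. Anal.} 212 (2004).
\bibitem{LLZ} G. Lambert, T. Lebl\'e, O. Zeitouni, Law of large numbers for the maximum of the two-dimensional Coulomb gas potential, \emph{Electron. J. Probab.} 29 (2024).
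\bibitem{La} R. Lang, Unendlich-dimensionale Wienerprozesse mit Wechselwirkung I, \emph{Z. Wahrsch. Verw. Gebiete} 38 (1977).
\bibitem{Leb} T. Lebl\'e, DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP, arXiv:2410.04958.
\bibitem{Le} M. Lewin, Coulomb and Riesz gases: the known and the unknown, arXiv:2202.09240.
\bibitem{LS} V.\,A. Liskevich, Yu.\,A. Semenov, Dirichlet operators: a priori estimates and the uniqueness problem, \emph{J. Funct. Anal.} 109 (1992).
\bibitem{Os96} H. Osada, Dirichlet form approach to infinite-dimensional Wiener processes with singular interactions, \emph{Comm. Math. Phys.} 176 (1996).
\bibitem{Os12} H. Osada, Infinite-dimensional stochastic differential equations related to random matrices, \emph{Probab. Theory Related Fields} 153 (2012).
\bibitem{OO} H. Osada, S. Osada, Infinite-dimensional stochastic differential equations for Coulomb random point fields, arXiv:2508.21658.
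\bibitem{OT14} H. Osada, H. Tanemura, Cores of Dirichlet forms related to random matrix theory, arXiv:1405.4304.
\bibitem{OT20} H. Osada, H. Tanemura, Infinite-dimensional stochastic differential equations and tail $\sigma$-fields, \emph{Probab. Theory Related Fields} 177 (2020).
\bibitem{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics I}, Academic Press, 1980.
\bibitem{Sp86} H. Spohn, Equilibrium fluctuations for interacting Brownian particles, \emph{Comm. Math. Phys.} 103 (1986).
\bibitem{Sp87} H. Spohn, Interacting Brownian particles: a study of Dyson's model, in \emph{Hydrodynamic Behavior and Interacting Particle Systems}, Springer, 1987.
\bibitem{Th} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, \emph{Comm. Pure Appl. Math.} 77 (2024).
\end{thebibliography}

\end{document}
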